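\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\conv}{\operatorname{conv}}

\title{The Upper Bound Problem for Centrally Symmetric Polytopes,\\ Off the Grid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This work studies how many faces a centrally symmetric polytope with $n$ vertices can have. The question has been open already for edges in dimension four, where the known bounds are about $\frac34\binom n2$ and $\frac{15}{16}\binom n2$. It is shown that the answer is $\frac34\binom n2+O(n)$, which determines every maximal face number in dimension four up to a linear term. In dimension $d$, the largest number of facets is shown to be asymptotically an $e^{-\Theta(d)}$ fraction of that of the cyclic polytope, where the previous upper bound was $1-2^{-d}$. The proofs rest on the dual certificates of off-the-grid compressed sensing. Every large vertex set contains pairs of points that act like a point and a tangent of a continuous dictionary, and these pairs force derivative conditions on the certificates.
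\end{abstract}

\section{Introduction}

The Upper Bound Theorem says that no $d$-dimensional polytope with $n$ vertices has more faces than the cyclic polytope \cite{McM}. Many polytopes that arise in analysis and signal processing, however, are unit balls of norms, and so are \emph{centrally symmetric}: $P=-P$. It has been known since the 1960s that symmetry restricts the faces in ways that have no combinatorial explanation \cite{Gru,MS}. The size of this effect has remained unknown. Even the leading term of the maximal number of edges in dimension four, the first nontrivial case, has not been determined \cite{BN,NovikSurvey}.

We determine it using an idea from sparse recovery. Tang, Bhaskar, Shah and Recht \cite{TBSR} study a symmetric convex body whose extreme points, or \emph{atoms}, form a continuum. They show that a few atoms span a face by producing a dual polynomial that interpolates prescribed signs at those atoms and has \emph{zero derivative} there. Each atom thus costs the certificate a value and a derivative. A polytope has finitely many vertices and no derivatives. Our main observation is that the derivative conditions return once the vertices are numerous, however they are placed. This turns a method for constructing faces into an obstruction to their existence.

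To state the results, let $F_j(d,n)$ be the largest number of $j$-dimensional faces of a centrally symmetric $d$-polytope with $n$ vertices. Throughout, $n\ge 2d$ is even.

\begin{theorem}\label{thm:four}
There is a numerical constant $C$ such that
\[
\frac38n^2-\frac{n+1}2\;\le\;F_1(4,n)\;\le\;\frac38n^2+Cn .
\]
Moreover, $F_2(4,n)=\frac34n^2+O(n)$ and $F_3(4,n)=\frac38n^2+O(n)$.
\end{theorem}

The lower bound comes from a construction of Barvinok, Lee and Novik \cite{BLN1,BLN2}. The new part is the upper bound, which replaces the bound $\frac{15}{32}n^2$ of Barvinok and Novik \cite{BN}. The same mechanism works in all dimensions. Write $f_j(C_{d,n})$ for the number of $j$-faces of the cyclic $d$-polytope with $n$ vertices.

\begin{theorem}\label{thm:high}
Let $d\ge2$ and $k=\lfloor d/2\rfloor$. For $k-1\le j\le d-1$ the limit
\[
\gamma_d=\lim_{n\to\infty}\frac{F_j(d,n)}{f_j(C_{d,n})}
\]
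exists and does not depend on $j$. There are numerical constants $c,C>0$ such that
\[
c\,(0.501)^k\;\le\;\gamma_d\;\le\;Ce^{-ck}.
\]
\end{theorem}

The earlier bounds were $\gamma_d\le1-2^{-d}$ and a lower bound of order $2^{-k}$ \cite{BN,BLN1}. They left open whether $\gamma_d$ tends to $0$ or to $1$. In this notation Theorem~\ref{thm:four} gives $\gamma_4=3/4$.

\begin{remark}
{\bf (Spheres)} There are centrally symmetric simplicial $(d-1)$-spheres with arbitrarily many vertices in which every set of $\lfloor d/2\rfloor$ vertices without an antipodal pair is a face \cite{Joc,NZ}. The analogue of $\gamma_d$ for spheres is therefore $1$, and both theorems measure an effect of convexity.
\end{remark}

\begin{remark}
{\bf (Sparse Recovery)} Faces of a centrally symmetric polytope correspond to the signed supports that $\ell_1$ minimization recovers \cite{Don}. Suppose the length of the signal tends to infinity. With four measurements, the best possible matrix recovers three quarters of the signed supports of size two. With $2k$ measurements, it recovers an exponentially small fraction of those of size $k$. For nonnegative signals, in contrast, $2k+1$ measurements recover them all.
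\end{remark}

\begin{remark}
{\bf (Constants)} The constant $C$ in Theorem~\ref{thm:four} is very large, and we do not find $F_1(4,n)$ exactly. Theorem~\ref{thm:high} determines $\log\gamma_d$ only up to a constant factor for large $d$.
\end{remark}

Section~\ref{sec:cert} translates faces into certificates and proves the proposition that supplies the derivative conditions. Section~\ref{sec:prior} reviews earlier work and the tools we borrow. The two theorems are proved in Sections~\ref{sec:four} and~\ref{sec:high}, and Section~\ref{sec:conclusion} lists what remains open.

\section{Faces and Dual Certificates}\label{sec:cert}

A \emph{dictionary} is a set $U$ of $m\ge d$ vectors in $\R^d$, called atoms. Its polytope is $P(U)=\conv(\pm U)$. A \emph{signed $k$-set} is a pair $(S,s)$ with $S\subset U$, $|S|=k$ and $s\in\{\pm1\}^S$. It is \emph{certified} if some linear functional $c$, its certificate, satisfies
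\begin{equation}\label{eq:cert}
c(u)=s_u\quad(u\in S),\qquad\qquad |c(u)|<1\quad(u\in U\setminus S).
\end{equation}
A dictionary is \emph{generic} if any $d$ atoms are linearly independent and no affine hyperplane missing the origin contains $d+1$ points of $\pm U$. Generic dictionaries are dense.

\subsection{Counting Faces by Counting Certificates}

The following standard facts are proved in Appendix~\ref{app:basic}.

\begin{lemma}\label{lm:basic}
Let $d\ge2$ and $1\le k\le d$.
\begin{enumerate}
\item If $U$ is generic, then $P(U)$ is simplicial, and its $(k-1)$-faces correspond bijectively to the certified signed $k$-sets.
\item $F_j(d,2m)$ is the maximum of $f_j(P(U))$ over generic dictionaries with $m$ atoms.
\item The ratio $F_{k-1}(d,2m)\big/\big(2^k\binom mk\big)$ is nonincreasing in $m$.
\item In any dictionary with $m$ atoms in $\R^d$, at most $F_{k-1}(d,2m)$ certified signed $k$-sets have linearly independent atoms.
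\end{enumerate}
\end{lemma}

Let $\varphi(d,k)$ be the limit of the ratio in part 3. It is the largest possible fraction of $k$-sets of vertices that span $(k-1)$-faces, as the number of vertices grows. By part 4, it is nondecreasing in $d$.

\subsection{Twin Atoms and Flat Certificates}

Let $U$ be generic and $V\subset U$. Two atoms $a,a'\in V$ are \emph{twins in $V$} if no hyperplane spanned by $d-1$ atoms of $V\setminus\{a,a'\}$ separates them. Twins need not be close. Still, $a'-a$ plays the role of a tangent vector, and $c(a)=c(a')$ plays the role of a vanishing derivative.

\begin{proposition}[Flat Certificates]\label{pro:flat}
Let $B_1,\dots,B_k$ be disjoint subsets of $V$, each a single atom or a pair of twins in $V$, and let $s\in\{\pm1\}^k$. Suppose that $(\{a_1,\dots,a_k\},s)$ is certified for every choice of $a_i\in B_i$. Then there is a linear functional $c$ with
\begin{equation}\label{eq:flat}
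c=s_i\ \text{ on } B_i\quad(1\le i\le k),\qquad\qquad |c|\le1\ \text{ on } V.
\end{equation}
\end{proposition}

\begin{proof}
Put $W=\bigcup_iB_i$, and $\sigma_v=s_i$ for $v\in B_i$. Condition \eqref{eq:flat} asks that the subspace $\{(c(v))_{v\in V}\}$ of $\R^V$ meet a compact box. The orthogonal complement of this subspace is the space of \emph{relations}, the vectors $h$ with $\sum_vh_vv=0$. By the separation theorem, it suffices to show that every relation satisfies
\begin{equation}\label{eq:nsp}
\sum_{v\in W}\sigma_vh_v\le\sum_{v\in V\setminus W}|h_v| .
\end{equation}
Every relation is a sum of relations of minimal support, each of which agrees with it in sign wherever the summand is nonzero \cite{Roc}. Both sides of \eqref{eq:nsp} are additive over such a sum. We may therefore assume that $h$ has minimal support, which then consists of exactly $d+1$ atoms.

Suppose the support contains both twins $a,a'$ of some $B_i$. Let $\ell\ne0$ be a functional vanishing on the other $d-1$ atoms of the support. Then $h_a\ell(a)+h_{a'}\ell(a')=0$, and $\ell(a),\ell(a')$ are nonzero with the same sign. So $h_a$ and $h_{a'}$ have opposite signs.

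Hence each $B_i$ contains at most one atom $v$ with $s_ih_v>0$. Call it $a_i$, choosing $a_i\in B_i$ arbitrarily if there is none. Every other $v\in W$ has $\sigma_vh_v=-|h_v|$. A certificate $c$ for $(\{a_1,\dots,a_k\},s)$ gives
\[
0=\sum_vh_vc(v)\ge\sum_is_ih_{a_i}-\sum_{v\notin\{a_1,\dots,a_k\}}|h_v|=\sum_{v\in W}\sigma_vh_v-\sum_{v\in V\setminus W}|h_v| .\qedhere
\]
\end{proof}

\section{Prior Art and Borrowed Ideas}\label{sec:prior}

Gr\"unbaum \cite{Gru} showed that in a centrally symmetric $4$-polytope with $12$ vertices, some non-antipodal pair of vertices is not an edge. McMullen and Shephard \cite{MS} extended this by analysing the linear relations among the vertices, a point of view that we also take. Linial and Novik \cite{LN} found, up to constants, the largest $k$ for which \emph{all} signed $k$-sets can be faces.

The study of the \emph{number} of faces for large $n$ was taken up by Barvinok and Novik \cite{BN}. By a volume argument they proved $F_1(d,n)\le(1-2^{-d})n^2/2$, which implies $\varphi(d,k)\le1-2^{-d}$ for $k\ge2$. They obtained lower bounds from the symmetric moment curve, whose four-dimensional case had been analysed by Smilansky \cite{Smi}. Barvinok, Lee and Novik \cite{BLN1,BLN2,BLN3} improved the lower bounds by placing the vertices in small clusters on this and related curves. Novik's survey \cite{NovikSurvey} records the gap between $3/4$ and $15/16$ in dimension four as open. We know of no later improvement of these upper bounds.

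Certificates with prescribed values and vanishing derivatives were introduced for super-resolution by Cand\`es and Fernandez-Granda \cite{CFG}. Tang, Bhaskar, Shah and Recht \cite{TBSR} combined them with random signs and random sampling. In their analysis, a certificate evaluated at a test point is a linear form in the random signs, and concentration shows that it is small. Section~\ref{sec:signs} runs this argument in reverse. When the value and derivative conditions use up all dimensions, the corresponding linear forms are large. The paper \cite{TBSR} does not consider the upper bound problem.

Our combinatorial tools are classical: the stability theorem of Erd\H{o}s and Simonovits \cite{Erd67,Sim}, Erd\H{o}s's theorem on complete multipartite hypergraphs \cite{Erd64}, and the product Ramsey theorem \cite{GRS}. Lemma~\ref{lm:packing} is an instance of Dudley's packing argument \cite{Dud}. Our constructions use the curve of \cite{BN} and the clusters of \cite{BLN1}.

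\section{Proof of Theorem~\ref{thm:four}}\label{sec:four}

In this section $d=4$ and $n=2m$. Call a pair of atoms of a generic dictionary \emph{free} if all four of its sign patterns are certified, and let $G=G(U)$ be the graph of free pairs. Negating a certificate negates the signs, so a pair that is not free has at most two certified patterns. Thus
\begin{equation}\label{eq:edges}
f_1(P(U))\le2\binom m2+2e(G).
\end{equation}
We will show that $e(G)\le m^2/4+O(m)$. After recalling the extremal example, we proceed in three steps:
\begin{enumerate}
\item Use flat certificates to show that the common neighbors of two twins span few edges.
\item Deduce that $G$ is nearly bipartite if all its degrees exceed $m/2$.
\item Rule out minimum degree $m/2+C_0$ by testing the first step on random sets of six atoms.
\end{enumerate}

\subsection{A Detour: When the Atoms Lie on a Curve}

Let $a(t)=(\cos t,\sin t,\cos3t,\sin3t)$, so that $a(t+\pi)=-a(t)$. Fix $t_0$ and $0<\alpha<\pi/3$, and put $w=\cos(t-t_0)$ and $w_0=\cos\alpha>1/2$. The polynomial $Q(t)=(3w_0^2w-w^3)/(2w_0^3)$ is a linear functional of $a(t)$, and
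\[
1-Q(t)=\frac{(w-w_0)^2(w+2w_0)}{2w_0^3}.
\]
So $Q\le1$, with equality only at $t_0\pm\alpha$. Any two points of the curve at angular distance less than $2\pi/3$ are therefore exposed together.

Take $\lfloor m/2\rfloor$ atoms with $t$ within $\pi/20$ of $0$, and $\lceil m/2\rceil$ atoms with $t$ within $\pi/20$ of $\pi/2$. The points of $\pm U$ form four clusters. Two points that are not in opposite clusters are at distance at most $3\pi/5$. By Lemma~\ref{lm:basic},
\[
F_1(4,n)\ge\binom n2-\lfloor m/2\rfloor^2-\lceil m/2\rceil^2\ge\frac38n^2-\frac{n+1}2 .
\]

\subsection{Free Pairs in the Neighborhood of Twins}

Fix distinct atoms $b,b'$. For each other atom $q$, choose functionals $\xi_q\ne0$ and $\zeta_q$ with
\[
\xi_q(q)=\xi_q(b)=\xi_q(b')=0,\qquad\zeta_q(q)=\zeta_q(b)=0,\qquad\zeta_q(b')=1 .
\]
By genericity, the \emph{slope} $\rho_q(r)=\zeta_q(r)/\xi_q(r)$ is defined for all $r\in U\setminus\{q,b,b'\}$. It is injective there, since equal slopes would make $q,b$ and two further atoms linearly dependent.

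\begin{lemma}\label{lm:slope}
Let $R$ be a set of common neighbors of $b$ and $b'$ in $G$, and suppose that $b,b'$ are twins in $R\cup\{b,b'\}$. If $p,q\in R$ are adjacent, then $p$ maximizes or minimizes $\rho_q$ on $R\setminus\{q\}$, or $q$ maximizes or minimizes $\rho_p$ on $R\setminus\{p\}$.
\end{lemma}

\begin{proof}
Put $\tau=b'-b$. For every $r\in\pm R$ and $\theta\in[-1,1]$ there is a functional $g$ with
\begin{equation}\label{eq:g}
g(r)=1,\qquad g(b)=\theta,\qquad g(\tau)=0,\qquad|g|\le1\ \text{ on }R .
\end{equation}
For $\theta=\pm1$ this is Proposition~\ref{pro:flat}, and convex combinations give the other values of $\theta$.

For $\sigma=\pm1$, let $c_\sigma$ be a certificate with $c_\sigma(p)=1$ and $c_\sigma(q)=\sigma$. Put $\eta_\sigma=c_\sigma(\tau)$. Expand $r\in\pm(R\setminus\{p,q\})$ in the basis $p,q,b,\tau$:
\[
r=xp+zq+\beta b+y\tau .
\]
By genericity, $x,y,z$ are nonzero. Suppose that $x>0$, and let $\sigma=\sign z$. Take $g$ as in \eqref{eq:g} with $\theta=c_\sigma(b)$. Then
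\[
1=g(r)\le x+|z|+\beta\theta=c_\sigma(r)-\eta_\sigma y<1-\eta_\sigma y ,
\]
so $\eta_\sigma y<0$. Put $\epsilon_\sigma=-\sign\eta_\sigma$, with either sign allowed if $\eta_\sigma=0$. We have shown that
\begin{equation}\label{eq:signs}
\sign(y/x)=\epsilon_\sigma,\qquad\sign(y/z)=\sigma\epsilon_\sigma,\qquad\text{where }\sigma=\sign(z/x).
\end{equation}
These ratios do not change when $r$ is negated, so \eqref{eq:signs} holds for all $r\in R\setminus\{p,q\}$. If $\epsilon_1=\epsilon_{-1}$, the sign of $y/x$ does not depend on $r$. Otherwise the sign of $y/z$ does not depend on $r$. The lemma follows from the identities
\[
\rho_q(r)-\rho_q(p)=\frac{y}{x\,\xi_q(p)},\qquad\qquad\rho_p(r)-\rho_p(q)=\frac{y}{z\,\xi_p(q)} .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:free}
Let $t=2^{120}+1$. Then $G$ does not contain the complete tripartite graph $K_{5,5,t}$.
\end{corollary}

\begin{proof}
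Otherwise let $R$ be the union of the two parts of size five. Its triples span $\binom{10}3=120$ hyperplanes. Two atoms $b,b'$ of the third part lie on the same side of each of them, so they are twins in $R\cup\{b,b'\}$. Each slope has one maximizer and one minimizer. By Lemma~\ref{lm:slope}, $R$ spans at most $2|R|=20$ edges. But it spans at least $25$.
\end{proof}

The Erd\H{o}s--Stone theorem and \eqref{eq:edges} now give $\varphi(4,2)=3/4$. The next two subsections reduce the error term to $O(m)$.

\subsection{Stability}

We use the stability theorem in the following form \cite{Erd67,Sim}. Let $K$ be a graph of chromatic number three and let $\delta>0$. For large $m$, every $K$-free graph with $m$ vertices and at least $m^2/4$ edges can be made bipartite by deleting at most $\delta m^2$ edges.

\begin{lemma}\label{lm:stable}
For each $\varepsilon\in(0,1/6)$ there is a constant $C_0$ such that the following holds for large $m$. If $G$ has minimum degree at least $m/2+C_0$, then there are disjoint nonempty sets $A_0,B\subset U$ such that $|B|\ge m/3$, the graph $G[A_0]$ has minimum degree at least $20$, and each vertex of $A_0$ has at most $\varepsilon m$ non-neighbors in $B$.
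\end{lemma}

\begin{proof}
Let $(A,B)$ be a maximum cut with $|B|\le m/2$. Every vertex has at least half of its neighbors, hence at least $m/4$, on the other side. Apply the stability theorem with $K=K_{5,5,t}$ and $\delta=\varepsilon/8$. The cut has at least $m^2/4-\delta m^2$ edges, so at most $\delta m^2$ pairs in $A\times B$ are non-adjacent.

Call a vertex \emph{exceptional} if it has at least $\varepsilon m$ neighbors on its own side. The neighborhood of such a vertex spans at least $\varepsilon m^2/4-\delta m^2=\varepsilon m^2/8$ edges. We claim that there are fewer than $L=\lceil4t/\varepsilon\rceil$ exceptional vertices.

If not, fix $L$ of them. For each pair $e$ of atoms, let $x_e$ count those of the $L$ vertices whose neighborhood contains $e$ as an edge. Then $\sum_ex_e\ge t\binom m2$, and therefore
\[
\sum_e\binom{x_e}t\ge\sum_e(x_e-t+1)\ge\binom m2 .
\]
So some $t$ of the $L$ vertices have a common neighborhood that spans at least $\binom m2/\binom Lt$ edges. A graph without $K_{5,5}$ has $O(m^{9/5})$ edges \cite{KST}. For large $m$ we obtain a copy of $K_{5,5,t}$, contrary to Corollary~\ref{cor:free}.

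Put $C_0=L+20$, and let $A_0$ consist of the non-exceptional vertices of $A$. Each of them has at least $C_0$ neighbors in $A$, hence at least $20$ in $A_0$. Each also has at least $m/2-\varepsilon m$ neighbors in $B$. Since $|B|\le m/2$, the remaining assertions follow.
\end{proof}

\subsection{Random Test Sets}

We cannot expect two atoms of $B$ to be twins with respect to all of $A_0$. It is enough that they be twins with respect to most small subsets.

\begin{lemma}\label{lm:packing}
For each $\kappa>0$ there is a number $T_0$ with the following property. Let $B'\subset U$ have at least $T_0$ atoms, and let $R$ be a random subset of $U\setminus B'$ with at most six atoms and any distribution. Then some distinct $b,b'\in B'$ are twins in $R\cup\{b,b'\}$ with probability at least $1-\kappa$.
\end{lemma}

\begin{proof}
Suppose not. Put $T=|B'|$ and draw $N=\lceil2\kappa^{-1}\log T\rceil$ independent copies of $R$. The triples within these copies span at most $20N$ hyperplanes, none of which meets $B'$. A given pair in $B'$ is separated by none of them with probability at most $e^{-\kappa N}\le T^{-2}$. So in some outcome all pairs are separated. The hyperplanes cut $\R^4$ into at most $(20N+1)^4$ regions. Thus $T\le(20N+1)^4$, which is false for large $T$.
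\end{proof}

\begin{proposition}\label{pro:degree}
There are numerical constants $C_0,m_0$ such that for $m\ge m_0$, the graph $G$ has a vertex of degree less than $m/2+C_0$.
\end{proposition}

\begin{proof}
Put $\kappa=10^{-5}$ and $\varepsilon=\kappa/36$, and take $C_0$ from Lemma~\ref{lm:stable}. Suppose that the conclusion fails for some large $m$. Let $A_0,B$ be given by that lemma, and put $H=G[A_0]$.

Choose an ordered edge $(p,q)$ of $H$ uniformly. Then choose $H$-neighbors $r_1,r_2$ of $q$ and $r_3,r_4$ of $p$, uniformly and independently. Put $R=\{p,q,r_1,r_2,r_3,r_4\}$.

The average over $b\in B$ of the probability that $b$ has a non-neighbor in $R$ is at most $6\varepsilon m/|B|\le\kappa/2$. For at least half of the atoms of $B$, this probability is therefore at most $\kappa$. Apply Lemma~\ref{lm:packing} to these atoms. We obtain fixed $b,b'$ such that $R$ satisfies the hypotheses of Lemma~\ref{lm:slope} with probability at least $1-3\kappa$. By that lemma, the event
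\[
\mathcal E=\big\{\rho_q(r_1)<\rho_q(p)<\rho_q(r_2)\ \text{ and }\ \rho_p(r_3)<\rho_p(q)<\rho_p(r_4)\big\}
\]
has probability at most $3\kappa$.

Now order the $\Delta\ge20$ neighbors of $q$ in $H$ by $\rho_q$. Call one of them \emph{central for $q$} if at least $\Delta/10$ neighbors lie on each side of it. At most $2(\Delta/10+1)\le0.3\Delta$ neighbors are not central. Given $q$, the vertex $p$ is uniform among the neighbors of $q$, and the same holds with $p$ and $q$ exchanged. With probability at least $0.4$, each of $p,q$ is thus central for the other. Hence $\Pr(\mathcal E)\ge0.4\cdot10^{-4}=4\kappa$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Deleting an atom preserves all free pairs among the others. By Proposition~\ref{pro:degree} and induction,
\[
e(G)\le\binom{m_0}2+\sum_{i\le m}\Big(\frac i2+C_0\Big)=\frac{m^2}4+O(m).
\]
Then \eqref{eq:edges} gives $f_1(P(U))\le\frac32m^2+O(m)=\frac38n^2+O(n)$. Every simplicial $4$-polytope satisfies $f_2=2(f_1-f_0)$ and $f_3=f_1-f_0$. Lemma~\ref{lm:basic} completes the proof.
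\end{proof}

\section{Proof of Theorem~\ref{thm:high}}\label{sec:high}

Let $k=\lfloor d/2\rfloor$ and $k-1\le j\le d-1$. By the Dehn--Sommerville equations \cite{Gru}, a simplicial $d$-polytope with at most $n$ vertices has $f_j=c_{d,j}f_{k-1}+O(n^{k-1})$, where $c_{d,j}>0$ and the implied constant depend only on $d,j$. The cyclic polytope has $f_{k-1}=\binom nk$. Lemma~\ref{lm:basic} therefore shows that $\gamma_d$ exists and equals $\varphi(d,k)$. It remains to estimate this number.

\subsection{Reduction to a Dictionary of Twins}

\begin{lemma}\label{lm:twins}
Let $M\ge k+1$ and $\eta>0$. There is a generic dictionary $V=\{a_1,a_1',\dots,a_M,a_M'\}$ in $\R^d$ with the following property. For at least a fraction $\varphi(d,k)-\eta$ of the pairs $(S,s)$ with $S\subset[M]$, $|S|=k$ and $s\in\{\pm1\}^S$, some functional $c$ satisfies
\begin{equation}\label{eq:twinflat}
c(a_i)=c(a_i')=s_i\quad(i\in S),\qquad\qquad|c|\le1\ \text{ on }V .
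\end{equation}
\end{lemma}

\begin{proof}
Let $m$ be large. By Lemma~\ref{lm:basic}, some generic dictionary $U$ with $m$ atoms certifies at least a fraction $\varphi=\varphi(d,k)$ of its signed $k$-sets. The \emph{pattern} of an ordered $M$-tuple of distinct atoms is the set of pairs $(S,s)$ that index signed sets certified in $U$. On average, a pattern contains at least a fraction $\varphi$ of all pairs. So for at least a fraction $\eta$ of the tuples, it contains at least a fraction $\varphi-\eta$. One such pattern $\mathcal P$ is shared by at least $\delta m^M$ tuples, where $\delta>0$ does not depend on $m$.

By Erd\H{o}s's theorem \cite{Erd64}, for every $N$ and all large $m$, a subset of $U^M$ of density $\delta$ contains a product $A_1\times\dots\times A_M$ with $|A_i|=N$. Apply this to the tuples with pattern $\mathcal P$. The sets $A_i$ are disjoint, since these tuples have distinct entries.

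Order each $A_i$. Color each choice of increasing pairs $(a_i,a_i')$ from $A_i$, $i\in[M]$, by the signs of all $d\times d$ minors of the matrix $(a_1,a_1',\dots,a_M,a_M')$. The number of colors does not depend on $N$. For large $N$, the product Ramsey theorem \cite{GRS} gives triples $a_i<a_i'<a_i''$ in $A_i$ such that all choices of one pair from each triple have the same color.

Let $V$ consist of the atoms $a_i,a_i'$. Replacing $(a_i,a_i')$ by $(a_i',a_i'')$ preserves the color. Hence $\det(a_i,v_1,\dots,v_{d-1})$ and $\det(a_i',v_1,\dots,v_{d-1})$ have the same sign for all distinct $v_1,\dots,v_{d-1}\in V\setminus\{a_i,a_i'\}$. So $a_i,a_i'$ are twins in $V$. Proposition~\ref{pro:flat} gives \eqref{eq:twinflat} for every $(S,s)\in\mathcal P$.
\end{proof}

\subsection{Random Supports and Random Signs}\label{sec:signs}

We use two concentration inequalities. First, the sum of $\ell$ numbers drawn without replacement from a list in $[0,1]$ exceeds its mean by $u>0$ with probability at most $e^{-2u^2/\ell}$ \cite{Hoe}. Second, if $\Pi$ is an orthogonal projection of rank $r$ and $\epsilon$ is a vector of independent uniform signs, the Hanson--Wright inequality \cite{RV} gives
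\begin{equation}\label{eq:hw}
\Pr\big(\|\Pi\epsilon\|_2^2\le r/2\big)\le2e^{-c_1r}
\end{equation}
with a numerical constant $c_1>0$.

\begin{proposition}\label{pro:decay}
Let $k\ge1024$, $d\in\{2k,2k+1\}$ and $\ell=\lfloor k/512\rfloor$. Then
\[
\varphi(d,k)\le e^{-\ell/2^{15}}+2e^{-c_1\ell/4}.
\]
\end{proposition}

\begin{proof}
Take $V$ from Lemma~\ref{lm:twins} with $M=k+\ell$, and choose $(S,s)$ uniformly. Since $\eta$ is arbitrary, it suffices to bound the probability that \eqref{eq:twinflat} has a solution.

To a relation $h$ of $V$ attach the vector $x\in\R^M$ with $x_i=h_{a_i}+h_{a_i'}$. These vectors form a subspace $X$ of dimension at most $2M-d\le2\ell$. Let $\lambda_i\in[0,1]$ be the diagonal entries of the orthogonal projection onto $X$, so that $\sum_i\lambda_i\le2\ell$. Put $J=[M]\setminus S$ and $\Lambda=\sum_{i\in J}\lambda_i$. The mean of $\Lambda$ is at most $2\ell^2/M\le\ell/256$. Hence
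\[
\Pr(\Lambda>\ell/128)\le e^{-\ell/2^{15}} .
\]
From now on, fix $S$ with $\Lambda\le\ell/128$.

Consider the relations with $h_{a_i'}=0$ for all $i\in J$. They form a space of dimension at least $2M-d-\ell\ge\ell-1\ge\ell/2$. The map $h\mapsto x$ is injective on this space. Indeed, if $x=0$, then $h$ is supported on the $2k\le d$ atoms indexed by $S$, which are independent. Let $X_J\subset X$ be the image.

The quadratic form $x\mapsto\sum_{i\in J}x_i^2$ has trace $\Lambda$ on $X$, and so has trace at most $\ell/128$ on $X_J$. At most $\ell/4$ of its eigenvalues on $X_J$ exceed $1/32$. Thus there is a subspace $Y\subset X_J$, depending on $S$ but not on $s$, with
\begin{equation}\label{eq:Y}
r:=\dim Y\ge\ell/4,\qquad\qquad\sum_{i\in J}x_i^2\le\tfrac1{32}\|x\|_2^2\quad(x\in Y).
\end{equation}

Extend $s$ to $\epsilon\in\{\pm1\}^M$ by independent uniform signs. Suppose that $c$ satisfies \eqref{eq:twinflat}, and put $z_i=c(a_i)$. For a relation as above, the flatness of $c$ on the twins indexed by $S$ gives
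\[
\langle z,x\rangle=\sum_{v\in V}h_vc(v)=0 .
\]
So $z$ is orthogonal to $Y$. The vector $\epsilon-z$ is supported on $J$ and has squared norm at most $4\ell$. Let $\Pi$ be the orthogonal projection onto $Y$. By \eqref{eq:Y},
\[
\|\Pi\epsilon\|_2^2=\|\Pi(\epsilon-z)\|_2^2\le\frac{4\ell}{32}\le\frac r2 .
\]
By \eqref{eq:hw}, this has probability at most $2e^{-c_1\ell/4}$.
\end{proof}

\subsection{Trigonometric Certificates}

For the lower bound we impose the value and derivative conditions on a trigonometric polynomial, as in \cite{CFG,TBSR}. The polynomial has to be bounded only at the atoms.

\begin{lemma}\label{lm:clusters}
For all integers $k\ge r\ge2$, we have $\varphi(2k,k)\ge2r\,(1-re^{-k/r})\,2^{-k}$.
\end{lemma}

\begin{proof}
Let $a(t)\in\R^{2k}$ have coordinates $\cos\nu t$ and $\sin\nu t$ for $\nu=1,3,\dots,2k-1$, and let $\mathcal T$ be the span of these functions. Every $Q\in\mathcal T$ satisfies $Q(t+\pi)=-Q(t)$. If $Q\ne0$, it has at most $4k-2$ zeros per period, counted with multiplicity. So it has at most $2k-1$ zeros in a half-open interval of length $\pi$.

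Consequently, for $t_1<\dots<t_k<t_1+\pi$ there is a unique $Q\in\mathcal T$ with
\[
Q(t_i)=1,\qquad Q'(t_i)=0\qquad(1\le i\le k),
\]
and the vectors $a(t_i)$ are independent. The derivative $Q'\in\mathcal T$ vanishes at each $t_i$ and, by Rolle's theorem, between consecutive nodes. These $2k-1$ zeros are therefore simple, and they are the only zeros of $Q'$ in $[t_1,t_1+\pi)$. Hence $Q$ decreases strictly from $1$ to $-1$ on $[t_k,t_1+\pi]$. Maxima and minima alternate, so every $t_i$ is a local maximum. It follows that
\begin{equation}\label{eq:below}
Q(t)<1\qquad\text{for }t\in(t_k-\pi,t_1+\pi)\setminus\{t_1,\dots,t_k\}.
\end{equation}

These polynomials have a common Lipschitz constant $L=L(k,r)$ when the nodes lie in a closed interval of length $\pi-\pi/(2r)$. By translation we may fix the interval. If $\|Q_\nu\|_\infty\to\infty$ along a sequence, a subsequence of $(Q_\nu-1)/\|Q_\nu\|_\infty$ converges to a nonzero member of $\mathcal T$. By Hurwitz's theorem the limit has $2k$ zeros in the interval, which is impossible.

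Choose $0<\varepsilon<\min\{\pi/(4r),1/(2L)\}$. Place $m/r$ atoms $a(t)$ within $\varepsilon$ of each of the angles $i\pi/r$, $0\le i<r$. Then $\pm U$ consists of $2r$ clusters. A \emph{window} is a set of $r$ consecutive clusters. It contains exactly one of $u,-u$ for every atom $u$.

Suppose that $k$ points of $\pm U$ lie in a window and meet all of its clusters. Their polynomial $Q$ is positive at every point of the window, by the Lipschitz bound. By \eqref{eq:below}, it is less than $1$ there except at the $k$ points. So it is a certificate. As $m\to\infty$, the fraction of signed $k$-sets of this kind is at least $2^{-k}(1-re^{-k/r})-o(1)$ for each window. The $2r$ windows give disjoint families.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Proposition~\ref{pro:decay} gives the upper bound, after enlarging $C$ to cover $k<1024$.

For the lower bound it suffices to treat $d=2k$. Put $\alpha_k=\varphi(2k,k)\,k^k/k!$, so that $\alpha_1=1$. We claim that $\alpha_k\ge\alpha_{k_1}\alpha_{k_2}$ when $k=k_1+k_2$. Place optimal dictionaries with $mk_1/k$ and $mk_2/k$ atoms in the two summands of $\R^{2k_1}\oplus\R^{2k_2}$. Direct sums of certificates are certificates. This gives at least $(1-o(1))(2m/k)^k\alpha_{k_1}\alpha_{k_2}$ certified sets with independent atoms, out of $(1+o(1))(2m)^k/k!$, and proves the claim.

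Lemma~\ref{lm:clusters} with $k=200$ and $r=40$ gives $\varphi(400,200)\ge58.4\cdot2^{-200}$. Since $k!\le e\sqrt k\,(k/e)^k$ and $e\sqrt{200}<38.5$, we get $\alpha_{200}\ge1.5\,(e/2)^{200}$. Using $k!/k^k\ge e^{-k}$ and $1.5^{1/200}>1.002$, we conclude that
\[
\varphi(2k,k)\ge e^{-k}\alpha_{200}^{\lfloor k/200\rfloor}\ge e^{-200}(0.501)^k .\qedhere
\]
\end{proof}

\section{Conclusion and Future Work}\label{sec:conclusion}

A symmetric polytope with many vertices is subject to the same derivative conditions as a continuous dictionary. This settles the upper bound problem in dimension four up to a linear term. It also shows that in high dimensions, central symmetry costs an exponential factor in the number of facets.

Several questions remain. First, what is the linear term of $F_1(4,n)$? Lemma~\ref{lm:slope} allows linearly many free pairs inside each side of the bipartition, and we do not know how many can occur together. Second, the proof above shows that $\varphi(2k,k)^{1/k}$ converges to a limit strictly between $1/2$ and $1$. Its value is unknown, and so are $\gamma_5$ and $\gamma_6$. Finally, Proposition~\ref{pro:decay} relies on $d$ being close to $2k$. It would be interesting to know how large $d/k$ must be before almost all $k$-sets can be faces.

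\begin{small}
\begin{thebibliography}{99}
\bibitem{BLN1} A.~Barvinok, S.~J.~Lee, and I.~Novik. Neighborliness of the symmetric moment curve. \emph{Mathematika}, 59, 2013.
\bibitem{BLN2} A.~Barvinok, S.~J.~Lee, and I.~Novik. Centrally symmetric polytopes with many faces. \emph{Israel J. Math.}, 195, 2013.
\bibitem{BLN3} A.~Barvinok, S.~J.~Lee, and I.~Novik. Explicit constructions of centrally symmetric $k$-neighborly polytopes and large strictly antipodal sets. \emph{Discrete Comput. Geom.}, 49, 2013.
\bibitem{BN} A.~Barvinok and I.~Novik. A centrally symmetric version of the cyclic polytope. \emph{Discrete Comput. Geom.}, 39, 2008.
\bibitem{CFG} E.~J.~Cand\`es and C.~Fernandez-Granda. Towards a mathematical theory of super-resolution. \emph{Comm. Pure Appl. Math.}, 67, 2014.
\bibitem{Don} D.~L.~Donoho. Neighborly polytopes and sparse solutions of underdetermined linear equations. Technical report, Stanford University, 2005.
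\bibitem{Dud} R.~M.~Dudley. Central limit theorems for empirical measures. \emph{Ann. Probab.}, 6, 1978.
\bibitem{Erd64} P.~Erd\H{o}s. On extremal problems of graphs and generalized graphs. \emph{Israel J. Math.}, 2, 1964.
\bibitem{Erd67} P.~Erd\H{o}s. Some recent results on extremal problems in graph theory. In \emph{Theory of Graphs (Rome, 1966)}, 1967.
\bibitem{GRS} R.~L.~Graham, B.~L.~Rothschild, and J.~H.~Spencer. \emph{Ramsey Theory}. Wiley, second edition, 1990.
\bibitem{Gru} B.~Gr\"unbaum. \emph{Convex Polytopes}. Interscience, 1967.
\bibitem{Hoe} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.}, 58, 1963.
\bibitem{Joc} W.~Jockusch. An infinite family of nearly neighborly centrally symmetric 3-spheres. \emph{J. Combin. Theory Ser. A}, 72, 1995.
\bibitem{KST} T.~K\H{o}v\'ari, V.~T.~S\'os, and P.~Tur\'an. On a problem of K.~Zarankiewicz. \emph{Colloq. Math.}, 3, 1954.
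\bibitem{LN} N.~Linial and I.~Novik. How neighborly can a centrally symmetric polytope be? \emph{Discrete Comput. Geom.}, 36, 2006.
\bibitem{McM} P.~McMullen. The maximum numbers of faces of a convex polytope. \emph{Mathematika}, 17, 1970.
\bibitem{MS} P.~McMullen and G.~C.~Shephard. Diagrams for centrally symmetric polytopes. \emph{Mathematika}, 15, 1968.
\bibitem{NovikSurvey} I.~Novik. A tale of centrally symmetric polytopes and spheres. In \emph{Recent Trends in Algebraic Combinatorics}. Springer, 2019.
\bibitem{NZ} I.~Novik and H.~Zheng. Highly neighborly centrally symmetric spheres. \emph{Adv. Math.}, 370, 2020.
\bibitem{Roc} R.~T.~Rockafellar. The elementary vectors of a subspace of $\R^N$. In \emph{Combinatorial Mathematics and Its Applications}. University of North Carolina Press, 1969.
\bibitem{RV} M.~Rudelson and R.~Vershynin. Hanson--Wright inequality and sub-gaussian concentration. \emph{Electron. Commun. Probab.}, 18, 2013.
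\bibitem{Sim} M.~Simonovits. A method for solving extremal problems in graph theory, stability problems. In \emph{Theory of Graphs (Tihany, 1966)}, 1968.
\bibitem{Smi} Z.~Smilansky. Convex hulls of generalized moment curves. \emph{Israel J. Math.}, 52, 1985.
\bibitem{TBSR} G.~Tang, B.~N.~Bhaskar, P.~Shah, and B.~Recht. Compressed sensing off the grid. \emph{IEEE Trans. Inform. Theory}, 59, 2013.
\end{thebibliography}
\end{small}

\appendix

\section{Proof of Lemma~\ref{lm:basic}}\label{app:basic}

\begin{proof}
1) The origin is interior to $P(U)$. By genericity each facet contains exactly $d$ points of $\pm U$. So every proper face is a simplex and contains no point of $\pm U$ other than its vertices. A functional with maximum $1$ on $P(U)$ exposes the face with vertices $s_uu$, $u\in S$, exactly when it satisfies \eqref{eq:cert}.

2) A centrally symmetric polytope with $2m$ vertices is $P(U)$ for a dictionary with $m$ atoms. Face numbers are lower semicontinuous in the Hausdorff metric \cite[Section 5.3]{Gru}, so a small generic perturbation of $U$ decreases none of them. Conversely, a generic $P(U)$ is simplicial and has at most $2m$ vertices. If it has fewer, attach flat pyramids to a pair of opposite facets. This adds two vertices, preserves symmetry and decreases no face number. Repeat until there are $2m$ vertices.

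3) Delete a uniformly random atom from an optimal generic dictionary with $m+1$ atoms, and then choose a uniformly random signed $k$-set of the remaining atoms. This set is uniform in the original dictionary, and any certificate it had remains valid. So some deletion does not decrease the certified fraction.

4) If the atoms of $S$ are independent, the equations in \eqref{eq:cert} have a nearby solution after any sufficiently small perturbation of $U$, and the strict inequalities persist. Perturb $U$ to a generic dictionary and apply parts 1 and 2.
\end{proof}

\end{document}
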